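\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Calabi-Yau threefolds of type $E_7$]{Six line configurations and Calabi-Yau threefolds of type $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
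The exceptional tube domain carries a canonical variation of Hodge structure with Hodge numbers $(1,27,27,1)$. We show that it is realized by Calabi-Yau threefolds with canonical singularities along a Hodge-generic locus of dimension seven. In particular, there are Calabi-Yau threefolds whose transcendental Hodge structure has Hodge group $E_7$, and algebraic families of them with monodromy Zariski dense in $E_7$. The threefolds are fibered by K3 surfaces with $H\oplus E_8(-1)$ lattice polarization. The fibration is obtained by deforming the periods of a pencil of double planes branched along six lines.
\end{abstract}
\maketitle

\section{Introduction}

In this article, we use double covers of the plane branched along six lines to construct Calabi-Yau threefolds with an exceptional Hodge group. The period map of these K3 surfaces was determined by Matsumoto, Sasaki and Yoshida \cite{MSY}. Their moduli space is an arithmetic quotient of a tube domain of rank two. Clingher, Malmendier and Shaska \cite{CMS} wrote Weierstrass models for them, and for their Van Geemen-Sarti partners, whose coefficients are modular forms on this domain.

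Gross \cite{Gross} attached a canonical variation of Hodge structure of Calabi-Yau type to every irreducible tube domain and raised the question of its geometric realization. Six lines give an answer in rank two. The analogous double covers of $\PP^3$ branched along eight planes do not give one in rank three \cite{GSSZ}. The case furthest from known geometry is the 27-dimensional domain $\mathcal D$ of the group $E_{7(-25)}$, where the variation has weight three and Hodge numbers $(1,27,27,1)$; see \cite{FL}. It cannot be built from abelian varieties \cite{Deligne}. Whether there are Calabi-Yau threefolds with these Hodge structures is recorded as an open question in \cite{GvG}, and it is related to the octonionic magic supergravity in \cite{GK}. Motives with Galois group $E_7$ were constructed by Yun \cite{Yun}. On the other hand, Kr\"amer, Litt and Maculan \cite{KLM} note that the local systems on the exceptional Shimura varieties are not known to come from geometry.

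By a \emph{Calabi-Yau threefold} we mean a projective threefold $X$ with canonical singularities, $\omega_X\cong\mathcal O_X$ and $h^1(\mathcal O_X)=h^2(\mathcal O_X)=0$. Its \emph{transcendental Hodge structure} $T(X)$ is the smallest rational Hodge substructure containing $H^{3,0}$ in the third cohomology of a resolution. Let $m_k$ run through the eleven monomials $xz^j$ with $0\le j\le 4$ and $z^j$ with $0\le j\le5$, where $x^iz^j$ has the index $k=42-14i-6j$. We consider the threefolds
\begin{equation}\label{main}
 y^2=x^3+z^7+\sum_k\,(v-2)^{k/2}\,g_k(v^3-3v)\,m_k(x,z),\qquad \deg g_k\le k/2 ,
\end{equation}
which are hypersurfaces of degree $84$ in $\PP(1,1,12,28,42)$. Our main result, Theorem~\ref{thm:main}, provides polynomials $g_k$ depending on seven parameters with the following property. \emph{The threefolds~(\ref{main}) have Calabi-Yau models $X$, and for very general parameters $T(X)$ has Hodge numbers $(1,27,27,1)$ and Hodge group $E_7$. Their periods fill a seven-dimensional submanifold of $\mathcal D$.} We do not realize the variation over all of $\mathcal D$, and we do not claim that the threefolds have smooth Calabi-Yau models.

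The construction starts from a unipotent matrix $S$ in $E_7\subset\operatorname{GL}_{56}$. We regard $S+S^t$ as the Gram matrix of 56 roots, whose reflections define a local system of rank twelve on the punctured projective line. A Mellin transform turns this local system into a bundle on $\PP^1$ with structure group $\C^*\cdot E_7$. The topological type of the bundle forces it to have a section, and this section is the period vector of a K3 fibration. Six lines enter through the subgroup $\SL_6\subset E_7$, and supply the positivity in the Hodge-Riemann relations.

Several of these ingredients have a history. The Riemann-Hilbert problem for difference equations goes back to Birkhoff \cite{Birkhoff}. Reflection groups attached to $S+S^t$ occur in Dubrovin's work \cite{Dubrovin}, and Stokes matrices in a reductive group in that of Boalch \cite{Boalch}. Controlling monodromy by twisting with characters is the theme of \cite{KatzConv}; it was used in \cite{KLM} to obtain $E_6$-local systems that are not of Shimura type. The relation between arrangements and exterior powers of one-variable integrals is due to Terasoma \cite{Terasoma}.

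The plan of the article is the following. Section~2 develops the Mellin transform and proves the existence of the section. In Section~3 we pass from a pencil of six-line configurations to a seven-parameter family of variations of K3 type on an even unimodular lattice. In Section~4 we construct the threefolds, using modular forms as Weierstrass coefficients, and describe their Hodge structures. The Hodge group is determined in Section~5.

\section{Reflection local systems and their Mellin transforms}

\subsection{Spaces of sections}
Let $\W$ be a set of $n$ elements, partitioned into \emph{clusters} $\W_1,\dots,\W_m$. We call a real matrix $S=(S_{ww'})$ \emph{admissible} if $S_{ww'}=\delta_{ww'}$ whenever $w\in\W_i$, $w'\in\W_j$ and $i\le j$, and if
\begin{equation}\label{admissible}
 S^{-t}S=-(1+N)\qquad\text{with}\qquad N^2=0 .
\end{equation}
Here $S^{-t}=(S^t)^{-1}$. Note that $S+S^t=-S^tN$.

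Let $\pi\colon\R^\W\to L$ be the quotient by the kernel of $S+S^t$, and give $L$ the non-degenerate form induced by $S+S^t$. We write $v_w$ for the standard basis and put $r_w=\pi(v_w)$. Then $(r_w,r_w)=2$, and distinct roots in one cluster are orthogonal. Let $\sigma_j$ be the product of the reflections in the roots $r_w$ with $w\in\W_j$.

\begin{lemma}\label{lem:coxeter}
For $w\in\W_j$ we have $\sigma_1\cdots\sigma_{j-1}r_w=\pi(S^{-t}v_w)$. Moreover, $\sigma_m\cdots\sigma_1=1$.
\end{lemma}
\begin{proof}
Let $y\in\R^\W$, and put $c_w=(\sigma_{j-1}\cdots\sigma_1\pi(y),r_w)$ for $w\in\W_j$. Applying $\sigma_j$ subtracts $\sum_{w\in\W_j}c_wr_w$. Hence $Sc=(S+S^t)y$, which gives the first claim. The full product sends $\pi(y)$ to $\pi(y-c)=\pi(y-Ny)$, and $Ny$ lies in the kernel of $\pi$.
\end{proof}

Fix angles $-\pi=\theta_0<\dots<\theta_m=\pi$ and complex numbers $\tau_w$ with
\[
 \sum_w\tau_w=0,\qquad \theta_{j-1}<\im\tau_w<\theta_j\quad\text{for } w\in\W_j .
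\]
We set $t=e^\tau$ and $a_w=e^{\tau_w}$. We call $a_w\cdot[1,\infty)$ the \emph{outer ray} and $a_w\cdot(0,1]$ the \emph{inner ray} of $w$. Regluing the constant sheaf $L$ across each outer ray by the reflection in $r_w$ gives a local system $\mathbb L$ on $\PP^1\setminus\{a_w\}$. It has no monodromy at $\infty$ by Lemma~\ref{lem:coxeter}.

\begin{definition}
For $k\in\Z$, let $H_k$ be the space of holomorphic $L_\C$-valued functions $\varphi$ on the complement of the outer rays in $\C$ such that:
\begin{enumerate}
\item in the sector $\theta_{j-1}<\arg t<\theta_j$, the component of $\varphi$ orthogonal to the roots of $\W_j$ is holomorphic, and so is $(t-a_w)^{k-1/2}(\varphi,r_w)$ for $w\in\W_j$, the power being cut along the outer ray;
\item $\varphi=O(1/t)$ as $t\to\infty$.
\end{enumerate}
\end{definition}

Thus $H_k=H^0(\PP^1,\mathcal V_k)$ for a vector bundle $\mathcal V_k$ extending $\mathbb L\otimes\mathcal O$.

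\begin{lemma}\label{lem:RR}
We have $H_k=0$ for $k\ll0$, and $\dim H_k=n(k-\frac12)$ for $k\gg0$.
\end{lemma}
\begin{proof}
If $\varphi$ lies in every $H_k$, then $(\varphi,r_w)$ vanishes near $a_w$, hence identically. So $\varphi=0$, and the first claim follows because the $H_k$ are finite-dimensional.

The flat connection on $\mathcal V_k$ has $n$ exponents equal to $\frac12-k$, and $\dim L$ exponents equal to $1$ at infinity. Hence $\deg\mathcal V_k=n(k-\frac12)-\dim L$. The form on $L$ identifies $\mathcal V_k^*\otimes\omega_{\PP^1}$ with $\mathcal V_{1-k}$. The second claim now follows from Riemann-Roch.
\end{proof}

\subsection{The Mellin transform}
For $\varphi\in H_k$ we define vectors $I^\pm\varphi(s)\in\C^\W$ by
\[
 I^+_w\varphi(s)=\int_{\tau_w}^{\tau_w+\infty}e^{s\tau}(\varphi,r_w)\,d\tau,\qquad
 I^-_w\varphi(s)=\int_{\tau_w-\infty}^{\tau_w}e^{s\tau}(\varphi,r_w)\,d\tau .
\]
The first integral uses boundary values from below in the $\tau$-plane. At $\tau_w$ we take finite parts; equivalently, each integral is half of a loop integral around its ray. The function $I^+\varphi$ is holomorphic for $\re s<1$, and $I^-\varphi$ for $\re s>0$. Estimates for $I^+$ and $I^-$ always refer to $|s|\to\infty$ in the half-planes $\re s\le\frac12$ and $\re s\ge\frac12$, respectively. We write $a^s=\operatorname{diag}(e^{s\tau_w})$.

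The operator $D=-t\,d/dt$ maps $H_k$ to $H_{k+1}$. Integration by parts gives $I^\pm D\varphi=s\,I^\pm\varphi$.

\begin{lemma}\label{lem:mellin}
With $\chi=e^{2\pi is}$ we have, for $0<\re s<1$,
\begin{equation}\label{connection}
 I^-\varphi=C(s)\,I^+\varphi,\qquad C(s)=\frac{S^t+\chi S}{1-\chi}=S^t\exp\Big(\frac{\chi}{\chi-1}\,N\Big).
\end{equation}
There is a linear map $\psi_k\colon H_k\to\C^\W$ with kernel $H_{k-1}$ such that
\begin{equation}\label{asymptotics}
\begin{split}
 I^+\varphi&=(-s)^{-3/2}s^k\,a^s\big(\psi_k(\varphi)+O(1/s)\big),\\
 I^-\varphi&=-i\,s^{-3/2}s^k\,a^s\big(\psi_k(\varphi)+O(1/s)\big).
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Let $\Phi_j$ be the integral of $e^{s\tau}\varphi\,d\tau$ over the line $\im\tau=\theta_j$. Cauchy's theorem gives
\[
 \Phi_j-\Phi_{j-1}=-\sum_{w\in\W_j}I^+_w\,r_w,\qquad (\Phi_{j-1},r_w)=I_w^-+I^+_w\quad(w\in\W_j).
\]
Since $\Phi_m=\chi\Phi_0$, we get $(1-\chi)\Phi_0=\sum_wI^+_wr_w$. Therefore $I^-=(1-\chi)^{-1}(S+S^t)I^+-SI^+$, which is~(\ref{connection}).

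Let $c_w(\tau-\tau_w)^{1/2-k}$ be the leading term of $(\varphi,r_w)$ on the lower side of the outer ray. Watson's lemma gives~(\ref{asymptotics}) with $\psi_k(\varphi)_w=(-1)^k\,\Gamma(\frac32-k)\,c_w$. Away from $\tau_w$, all $\tau$-derivatives of $(\varphi,r_w)$ are $O(e^{-\re\tau})$ on the outer ray and bounded on the inner ray. Integration by parts then shows that the estimates are uniform in the closed half-planes.
\end{proof}

\begin{lemma}\label{lem:basis}
There are elements $\varphi_i\in H_{k_i}$, $1\le i\le n$, with the following properties.
\begin{enumerate}
\item The $D^j\varphi_i$ with $j\geq0$ and $j+k_i\le k$ form a basis of $H_k$. The vectors $\psi_{k_i}(\varphi_i)$ form a basis of $\C^\W$, and $\sum k_i=3n/2$.
\item The matrices $A^\pm(s)$ with columns $I^\pm\varphi_i(s)$ have the same constant non-zero determinant.
\item Let $y^+$ and $y^-$ be holomorphic for $\re s<1$ and $\re s>0$, with $y^-=Cy^+$ and $a^{-s}y^\pm=O(|s|^{k-3/2})$. Then $y^\pm=I^\pm\varphi$ for a unique $\varphi\in H_k$.
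\end{enumerate}
\end{lemma}
\begin{proof}
Since $\psi_{k+1}D=\psi_k$, the images of the maps $\psi_k$ form an increasing filtration. By Lemma~\ref{lem:RR} it runs from $0$ to $\C^\W$. Lift a basis adapted to this filtration. This gives the bases in (1), and comparing $\sum_i(k-k_i+1)$ with $n(k-\frac12)$ gives $\sum k_i=3n/2$.

As $\det C=1$, the functions $\det A^\pm$ define one entire function. By~(\ref{asymptotics}) it is bounded and does not tend to zero, which proves (2). In (3), the vectors $(A^\pm)^{-1}y^\pm$ define one entire vector function. Its $i$-th entry is $O(|s|^{k-k_i})$, hence a polynomial $f_i$ of degree at most $k-k_i$. Then $\varphi=\sum f_i(D)\varphi_i$, and uniqueness follows from (1) and (2).
\end{proof}

\subsection{Admissible matrices in $E_7$}
Let $G$ be the simply connected complex group of type $E_7$, with Lie algebra $\g$, Cartan subalgebra $\h$ and 56-dimensional representation $V$. From now on $\W$ is the set of weights of $V$. We identify $\h$ with $\h^*$ so that roots have square $2$. Then the weights of $V$ have square $\frac32$, all squares in the weight lattice lie in $\frac12\Z$, and
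\begin{equation}\label{index}
 \sum_{w\in\W}\langle w,\lambda\rangle^2=12\,\langle\lambda,\lambda\rangle .
\end{equation}

We identify $V$ with $\C^\W$ by a basis of weight vectors $v_w$ in which the Chevalley generators $e_\alpha$ have entries $0,\pm1$ and satisfy $e_\alpha^t=e_{-\alpha}$. Then $G$ is defined over $\Q$ and stable under transposition. The invariant symplectic form has a matrix $J$ with
\begin{equation}\label{J}
 Jv_w=\pm v_{-w},\qquad J^2=-1,\qquad JgJ^{-1}=g^{-t}\quad(g\in G).
\end{equation}
There is an invariant quartic form $q$, and the stabilizer of the line $\C q$ in $\operatorname{GL}(V)$ is $\C^*\cdot G$; see \cite{BGL}. The $G$-orbit of the lines $\C v_w$ is the compact dual $\check{\mathcal D}\subset\PP(V)$ of $\mathcal D$. A point $[p]\in\check{\mathcal D}$ defines the flag
\begin{equation}\label{flag}
 \C p\ \subset\ \g p\ \subset\ p^\perp\ \subset\ V
\end{equation}
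of dimensions $1,28,55,56$. For $p=v_w$ this is the filtration by the eigenvalues $\frac32,\frac12,-\frac12,-\frac32$ of $w\in\h$.

For an arbitrary admissible matrix one would expect $H_0=0$, since $\chi(\mathcal V_0)=-28$. The situation is different for matrices in $G$.

\begin{proposition}\label{prop:section}
Let $S\in G$ be admissible with $N\in\g$, and let $\tau_w=w(u)$ for some $u\in\h$. Then $H_0\neq0$.

Suppose moreover that $H_0=\C\,\Omega$, and let $\re s<1$. Then $p=I^+\Omega(s)$ is non-zero and $[p]\in\check{\mathcal D}$. The map $\varphi\mapsto I^+\varphi(s)$ sends $H_1$ onto $\g p$, with kernel $\C\,(D-s)\Omega$.
\end{proposition}
\begin{proof}
Both $C(s)$ and $a^s$ lie in $G$. Hence the quartic forms $q\circ A^\pm(s)$ agree in the strip, and their coefficients are entire functions of $s$. By~(\ref{asymptotics}), the coefficient with indices $i_1,\dots,i_4$ is a polynomial of degree at most $k_{i_1}+\dots+k_{i_4}-6$. The terms of this degree give $q$ in the basis $\psi_{k_i}(\varphi_i)$.

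So the bundle $\mathcal E=\bigoplus\mathcal O(-k_i)$ on the projective $s$-line carries a quartic form with values in $\mathcal O(-6)$, which is equivalent to $q$ on every fiber, including the one at infinity. This reduces the structure group of $\mathcal E$ to $\C^*\cdot G$. By Grothendieck's theorem \cite{Grothendieck}, a principal bundle on $\PP^1$ with connected reductive group reduces to a maximal torus. As $\deg\mathcal E=-84$, we obtain
\[
 \mathcal E\cong\bigoplus_{w\in\W}\mathcal O\big(\langle w,\lambda\rangle-\tfrac32\big),
\]
where all $\langle w,\lambda\rangle$ lie in $\frac12+\Z$. In particular, $\lambda$ lies in the weight lattice.

If all $\langle w,\lambda\rangle$ were $\pm\frac12$, then~(\ref{index}) would give $\langle\lambda,\lambda\rangle=\frac76$, which is impossible. Since $\W=-\W$, some $\langle w,\lambda\rangle$ is at least $\frac32$. By Lemma~\ref{lem:basis} we have $H_k=H^0(\mathcal E(k))$, so $H_0\ne0$.

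If $\dim H_0=1$, then one weight $w$ has $\langle w,\lambda\rangle=\frac32$, and all weights other than $\pm w$ give $\pm\frac12$. Then $\langle\lambda,\lambda\rangle=\frac32$ by~(\ref{index}), and hence $\lambda=w$. In every fiber, the sections of $\mathcal E$ and of $\mathcal E(1)$ therefore span the first two steps of a flag~(\ref{flag}). Finally, $\dim H_1=29$, so the kernel is as stated.
\end{proof}

\section{From six lines to an even unimodular lattice}

\subsection{The subgroup $\SL_6$}
Let $\eps_1,\dots,\eps_6$ and $\delta_1,\delta_2,\delta_3$ be the weights of the standard representations of $\SL_6$ and $\SL_3$. Under the subgroup of $G$ of type $A_5+A_2$ we have
\begin{equation}\label{branching}
\begin{split}
 V&=\wedge^3\C^6\ \oplus\ (\C^6\otimes\C^{3*})\ \oplus\ (\C^{6*}\otimes\C^3),\\
 \g&=\mathfrak{sl}_6\oplus\mathfrak{sl}_3\ \oplus\ (\wedge^2\C^6\otimes\C^3)\ \oplus\ (\wedge^2\C^{6*}\otimes\C^{3*}).
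\end{split}
\end{equation}
Let $\rho\colon\SL_6\to G$ be the inclusion. It commutes with transposition and sends $-1$ to $-1$. Under $\rho$, the space $V$ is the sum of $\wedge^3\C^6$ and six summands of dimension six.

Put $w_0=\eps_1+\eps_2+\eps_3$, and consider the three orthogonal roots
\[
 \beta_a=w_0-\eps_a+\delta_a\quad(a=1,2,3),\qquad \beta_1+\beta_2+\beta_3=2w_0 .
\]
As clusters we take the classes of weights modulo the span of the $\beta_a$. The numbers $\langle w,\beta_a\rangle\in\{0,\pm1\}$ have odd sum, so either one or three of them are non-zero. Accordingly, there are 24 clusters of the form $\{w,w-\beta_a\}$, and one \emph{octet}
\[
 O=\{\tfrac12(\pm\beta_1\pm\beta_2\pm\beta_3)\}=\{\pm w_0\}\cup\{\pm(\eps_a-\delta_a):a=1,2,3\}.
\]
Each pair contains at most one weight of $\wedge^3\C^6$.

Let $\h_0\subset\h$ be the common kernel of the $\beta_a$. Fix a small $u_0\in\h_0$ such that $\im w(u_0)$ separates the clusters. Order the clusters by this value, and choose separating angles with $\theta_{m-j}=-\theta_j$. We always take $\tau_w=w(u)$, with $u$ in a small ball $\mathcal U\subset\h$ around $u_0$.

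Let $\Sigma\in\SL_6(\Z)$ have diagonal entries $1$, entries $\Sigma_{ij}=2$ when $\im\eps_i(u_0)>\im\eps_j(u_0)$, and all other entries zero. We set $S^0=\rho(\Sigma)$. A superscript $0$ marks the roots and coordinates attached to $S^0$.

\begin{lemma}\label{lem:odd}
The matrices $\Sigma$, with six clusters, and $S^0$ are admissible, and $N^0\in\g$. The vectors $n_w=r^0_w/\sqrt2$ span an odd unimodular lattice $\Lambda^0\subset L$ of rank twelve. The product $(n_w,n_{w'})$ is odd if and only if $w=w'$ or $w-w'$ is a root of $\SL_6$.
\end{lemma}
\begin{proof}
Let $\mathbf 1=(1,\dots,1)^t$, so that $\Sigma+\Sigma^t=2\cdot\mathbf 1\mathbf 1^t$. The entries of $\Sigma^{-t}\mathbf 1$ are alternately $\pm1$ in the order of the $\im\eps_i(u_0)$, so their sum is zero. Hence $\Sigma^{-t}\Sigma=-\exp(2E)$, where $E=-\Sigma^{-t}\mathbf 1\mathbf 1^t$ is conjugate under $\SL_6(\Z)$ to a nilpotent elementary matrix.

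Applying $\rho$, we find that $N^0/2$ is conjugate over $\Z$ to a Chevalley generator. Such a generator has square zero and rank twelve, and its non-zero elementary divisors equal one. Thus the integral matrix $\frac12(S^0+S^{0\,t})=-S^{0\,t}N^0/2$ defines a unimodular lattice of rank twelve. The required triangular shape is clear.

For the last claim write $\Sigma=1+2Z$, and use $S^0\equiv1+2\,d\rho(Z)\pmod 4$.
\end{proof}

According to~(\ref{branching}), $L$ is the orthogonal sum of six positive lines and a space $L'$ of dimension six. The latter is spanned by the twenty roots belonging to $\wedge^3\C^6$.

\subsection{A pencil of six-line configurations}
In this subsection $u\in\h_0\cap\mathcal U$, and we work with $S^0$. Put $b_i=e^{\eps_i(u)}$ and $f(z)=\prod_{i=1}^6(z-b_i)$. For $j=0,1,2$ we define $y_j(s)\in\C^6$ by
\begin{equation}\label{yj}
 y_j(s)_i=\int_{b_i}^{b_i\cdot\infty}\frac{z^{s+j}}{\sqrt{f(z)}}\,\frac{dz}{z}.
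\end{equation}

\begin{lemma}\label{lem:wedge}
The space $H_0$ is spanned by one element $\Omega$, and $I^{0,+}\Omega=y_0\wedge y_1\wedge y_2$. All twenty coordinates of $\psi^0_0(\Omega)\in\wedge^3\C^6$ are non-zero.
\end{lemma}
\begin{proof}
Apply Section~2 to $\Sigma$ and the points $b_i$. The local system is that of $\sqrt f$. For it, $H_0$ is zero and $H_1$ has the basis $z^j/\sqrt f$, $j=0,1,2$. So the degrees in Lemma~\ref{lem:basis} are $1,1,1,2,2,2$. We may take matrices $A^\pm\in\SL_6$ such that $y_0,y_1,y_2$ are the first columns of $A^+$.

Let $u'$ be the component of $u$ in $\mathfrak{sl}_3$, and put $\hat A^\pm=e^{su'}\rho(A^\pm)$. Then $\hat A^-=C^0\hat A^+$ by~(\ref{connection}). By~(\ref{asymptotics}),
\[
 \hat A^\pm=a^s\,B^\pm(s)\operatorname{diag}\big(s^{\langle w,\kappa\rangle}\big),\qquad\kappa=\tfrac12(-1,-1,-1,1,1,1),
\]
where $B^\pm$ and their inverses are bounded. One exponent $\langle w,\kappa\rangle$ equals $-\frac32$, and all others are larger.

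By Lemma~\ref{lem:basis}(3), the column with exponent $-\frac32$ is the transform of some $\Omega\in H_0$. For any $\varphi\in H_0$, the entire function $(\hat A^\pm)^{-1}I^{0,\pm}\varphi$ has one bounded entry, and its other entries tend to zero. Hence $\varphi\in\C\,\Omega$. The coordinates of $\psi_0^0(\Omega)$ are non-zero multiples of the Vandermonde determinants of three of the $b_i$.
\end{proof}

Consider the six lines $\ell_i=b_i^3-c_1b_i^2+c_2b_i-t$ in the projective plane with affine coordinates $c_1,c_2$. Let $\mathcal Y_t$ be the double cover branched along them, with the two-form
\[
 \omega_t=\frac{dc_1\wedge dc_2}{\sqrt{\ell_1\cdots\ell_6}}.
\]
The lines $\ell_i,\ell_j,\ell_k$ are concurrent exactly when $t=b_ib_jb_k$, so no four lines are ever concurrent. After rescaling $c_1,c_2$ by $t$, the same holds at $t=\infty$, where $t\,\omega_t$ has a non-zero limit. Thus every $\mathcal Y_t$, $t\in\PP^1$, is a K3 surface with rational double points. For general $t$, the periods of $\omega_t$ are carried by the orthogonal complement of the line class and the fifteen exceptional curves. This lattice has signature $(2,4)$.

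\begin{proposition}\label{prop:positive}
The space $L$ has signature $(10,2)$. The function $(1+|t|^2)\,(\Omega,\overline\Omega)$ is negative on all of $\PP^1$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:wedge}, $\Omega$ takes values in $L'$. For $w=\eps_i+\eps_j+\eps_k$, the minor $I^{0,+}_w\Omega$ is a triple integral over the rays of $b_i,b_j,b_k$. Substitute the elementary symmetric functions $c_1,c_2,t$ of the three variables $z_1,z_2,z_3$. The Jacobian is the Vandermonde determinant, and $f(z_1)f(z_2)f(z_3)=\ell_1\cdots\ell_6$.

Since the Mellin transform is injective, on the outer ray of $w$ the function $\pm(\Omega,r_w^0)$ is the integral of $\omega_t$ over a triangle with sides on $\ell_i,\ell_j,\ell_k$. The two lifts of the triangle form a cycle on $\mathcal Y_t$. So $(\Omega,r^0_w)$ is a period of $\omega_t$ over a rational cycle.

Next, the monodromy on $L'$ is absolutely irreducible. Indeed, it contains the reflections in the eighteen roots with $w\ne\pm w_0$. These span $L'$, because the product of all twenty reflections is trivial. Their graph of non-orthogonality is connected by Lemma~\ref{lem:odd}.

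Therefore the functions $(\Omega,y)$, $y\in L'$, form a real local system of rank six. It is contained in the system of periods of $\omega_t$, so the two coincide. By irreducibility their invariant forms are proportional. Thus there is a real $\gamma\neq0$ such that $(\Omega,\overline\Omega)=\gamma\int\omega_t\wedge\overline{\omega}_t$, and $\gamma$ times the form on $L'$ has signature $(2,4)$.

By simultaneous resolution, $(1+|t|^2)\int\omega_t\wedge\overline\omega_t$ is continuous and positive on $\PP^1$. At $t=a_w$, the vector $\Omega$ therefore spans a real plane that is definite with the sign of $\gamma$. Its complement in $L'$ is definite with the opposite sign and contains the positive vector $r^0_w$. Hence $\gamma<0$.
\end{proof}

\subsection{Rotation of the roots}
For $u\in\h_0$, all roots of a cluster sit at the same point, and the local system depends only on their span. We use this freedom to change the roots before we separate the points. Let
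\[
 R=\prod_{a=1}^3\exp\big(\tfrac\pi4(e_{\beta_a}-e_{-\beta_a})\big),\qquad S=R^t\,S^0R\ \in G .
\]
The matrix $R$ is orthogonal, commutes with $J$, and preserves the span of each cluster. Hence $S$ is admissible, with $N=R^{-1}N^0R\in\g$. Its space $L$ is the same as before, with $\pi=\pi^0R$. For $u\in\h_0$, the matrices $S$ and $S^0$ define the same spaces $H_k$, and
\begin{equation}\label{frames}
 I^{0,\pm}=R\,I^\pm,\qquad\psi_k^0=R\,\psi_k .
\end{equation}

\begin{lemma}\label{lem:lattice}
The roots $r_w$ lie in an even unimodular lattice $\Lambda\subset L$. The matrix $JS$ induces an involution $K\in O(\Lambda)$.
\end{lemma}
\begin{proof}
For a pair $\{w,w'\}$ the new roots have the form $\pm n_w\pm n_{w'}$. For the octet they have the form $\frac12\sum_{w\in O}\pm n_w$. Being orthogonal, any two of the latter differ in exactly four signs. Let $r$ be one of them.

The octet contains one weight from each six-dimensional summand. A weight of $\wedge^3\C^6$ shares at least two indices with exactly one of $w_0$ and $-w_0=\eps_4+\eps_5+\eps_6$. By Lemma~\ref{lem:odd}, $(2r,n_w)$ is therefore odd for every $w$. So $2r$ is a characteristic vector of $\Lambda^0$ of square eight. If $\Lambda^0_{\rm ev}$ is the even sublattice, then
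\[
 \Lambda=\Lambda^0_{\rm ev}+\Z r
\]
is even and unimodular, and it contains every $r_w$. In particular, $S$ is an integral matrix.

By~(\ref{J}), the matrix $JS=S^{-t}J$ preserves $S+S^t$ and has square $1+N$. It therefore induces an involution $K\in O(L)$. In the original frame $K$ is induced by the integral matrix $JS^0$, so it preserves $\Lambda^0_{\rm ev}$. Since $JS$ is integral, $Kr\in\Lambda$.
\end{proof}

\subsection{The deformation and its symmetry}
From now on we use the matrix $S$, and we shrink $\mathcal U$ when necessary.

\begin{theorem}\label{thm:VHS}
For all $u\in\mathcal U$, the space $H_0$ is spanned by an element $\Omega_u$ that depends holomorphically on $u$. It satisfies $(\Omega_u,\Omega_u)=0$, and $(1+|t|^2)(\Omega_u,\overline\Omega_u)<0$ on $\PP^1$. Hence $\Omega_u$ is the period vector of a polarized variation of Hodge structure $\mathbb T_u$ with Hodge numbers $(1,10,1)$ on the lattice $\Lambda(-1)\cong H\oplus H\oplus E_8(-1)$.
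\end{theorem}
\begin{proof}
The bundles $\mathcal V_0$ form a holomorphic family over $\mathcal U$, because $u$ enters the gluing only through the functions $(t-a_w)^{1/2}$. We have $\dim H_0\ge1$ by Proposition~\ref{prop:section}, with equality at $u_0$ by Lemma~\ref{lem:wedge}. Semicontinuity and Grauert's theorem give $\Omega_u$.

The function $(\Omega_u,\Omega_u)$ is entire in $t$ and vanishes at infinity, so it is zero. The function $(1+|t|^2)(\Omega_u,\overline\Omega_u)$ is continuous on $\PP^1\times\mathcal U$. By Proposition~\ref{prop:positive} it is negative on $\PP^1\times\{u_0\}$, hence for all $u$ near $u_0$. The monodromy preserves $\Lambda$ by Lemma~\ref{lem:lattice}.
\end{proof}

For $\varphi\in H_k$, let $\varphi^\infty$ be its continuation from the negative real axis to the complement of the closed inner rays in $\PP^1$. We set $\iota\varphi(t)=K\varphi^\infty(1/t)$.

\begin{lemma}\label{lem:inversion}
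The map $\iota$ lifts $t\mapsto1/t$ to an involution of $\mathbb T_u$, and $\iota\Omega_u=\pm t\,\Omega_u$ with a sign independent of $u$. It matches the inner ray of $w$, with coefficient $r_w$, and the outer ray of $-w$, with coefficient $\pi(Jv_w)$.
\end{lemma}
\begin{proof}
In the $j$-th sector, $\varphi^\infty$ is the continuation of $\sigma_1\cdots\sigma_{j-1}\varphi$ from the lower edge. By Lemma~\ref{lem:coxeter}, it satisfies the first condition in the definition of $H_k$ with the roots $\pi(S^{-t}v_w)$ and with cuts along the inner rays. Now $a_{-w}=1/a_w$ and $Kr_w=\pi(S^{-t}Jv_w)$. This proves the statement about rays, and shows that $\varphi\mapsto t^{-1}\iota\varphi$ is an involution of $H_k$. Apply this to $H_0=\C\,\Omega_u$.
\end{proof}

\section{The Calabi-Yau threefolds}

\subsection{Weierstrass models}
We use the following theorem of Brieskorn and Looijenga; see \cite{Looijenga} and \cite[Sections~3, 4]{HU}. There are modular forms $f_k$ of weight $k$ for $O^+(\Lambda(-1))$, that is, invariant holomorphic functions on a component of the cone of period vectors that are homogeneous of degree $-k$, with this property. For every period vector $\Omega$ in the component, the surface
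\begin{equation}\label{K3}
 y^2=x^3+z^7+\sum_kf_k(\Omega)\,m_k(x,z)
\end{equation}
in $\PP(1,6,14,21)$ is a K3 surface with rational double points. It is polarized by $H\oplus E_8(-1)$, and $\omega=dz\wedge dx/y$ has the period vector $\Omega$.

By Theorem~\ref{thm:VHS}, $F_k(t)=f_k(\Omega_u(t))$ is a polynomial of degree at most $k$. All weights $k$ are even, so Lemma~\ref{lem:inversion} gives $F_k(t)=t^kF_k(1/t)$. Hence
\[
 F_k(t)=t^{k/2}g_k(t+1/t),\qquad\deg g_k\le k/2 .
\]

Put $t=\xi^3$. Let $\mathcal S_u\to\PP^1$ be the family~(\ref{K3}) with coefficients $F_k(\xi^3)$. It is completed at infinity using the coordinates
\[
 (\xi',z',x',y')=(\xi^{-1},\ \xi^{-18}z,\ \xi^{-42}x,\ \xi^{-63}y),
\]
in which it has the same equation. We define $X_u$ as the quotient of $\mathcal S_u$ by the involution $(\xi,z,x,y)\mapsto(\xi',z',x',-y')$.

\begin{proposition}\label{prop:CY}
The variety $X_u$ is a Calabi-Yau threefold, birational to~(\ref{main}). Its holomorphic three-form pulls back to $\eta=(1+\xi)\,d\xi\wedge\omega$.
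\end{proposition}
\begin{proof}
All fibers of $\mathcal S_u$ have only rational double points, so $\mathcal S_u$ has rational Gorenstein singularities. At infinity, the relative dualizing sheaf is generated by $\xi^3\omega$. It follows that $h^1(\mathcal O)=h^2(\mathcal O)=0$ on $\mathcal S_u$, and hence on $X_u$. It also follows that the divisor of $\eta$ is the fiber over $\xi=-1$.

The involution sends $\omega$ to $-\xi^3\omega$ and so preserves $\eta$. It fixes the fiber over $\xi=-1$ pointwise, and acts by $y\mapsto-y$ on the fiber over $\xi=1$. Thus the divisor of $\eta$ is exactly the ramification divisor, and $K_{X_u}\sim0$. A finite quotient of a rational singularity is rational, so $X_u$ has canonical singularities.

With $\mu=(\xi-1)/\xi^2$, the functions $v=\xi+1/\xi$, $\mu^6z$, $\mu^{14}x$, $\mu^{21}y$ generate the field of invariants. They satisfy~(\ref{main}), because $\mu^kF_k(\xi^3)=(v-2)^{k/2}g_k(v^3-3v)$.
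\end{proof}

\subsection{The Hodge structure}
Pull $\mathbb T_u$ back to the $\xi$-line, and let $j$ be the inclusion of the complement of the singular points. By Zucker \cite{Zucker}, $H^1(\PP^1,j_*\mathbb T_{u,\Q})$ is a polarized Hodge structure of weight three. A square-integrable holomorphic one-form with values in $F^p$ has its class in $F^{p+1}$, and every class in $F^3$ arises in this way.

Let $W$ be the complement to the invariants of the deck group, and let $\zeta=e^{2\pi i/3}$. Then $W\otimes\Q(\zeta)=W'\oplus W''$, where $W'$ is the eigenspace whose complexification contains the class of $\xi\,\Omega_u\,d\xi/\xi$. An Euler characteristic count gives $\dim W'=56$. The lift of $\iota$ covering $\xi\mapsto1/\xi$ exchanges $W'$ and $W''$. By Lemma~\ref{lem:inversion} we can change its sign so that it fixes $(1+\xi)\,\Omega_u\,d\xi$. Let
\[
 U_u\subset W
\]
be its fixed part. Projection identifies $U_u\otimes\Q(\zeta)$ with $W'$, compatibly with the Hodge decompositions.

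\begin{lemma}\label{lem:T}
The Hodge structure $T(X_u)$ is isomorphic to the smallest Hodge substructure of $U_u$ containing the class of $(1+\xi)\,\Omega_u\,d\xi$.
\end{lemma}
\begin{proof}
Resolve the fibers of $\mathcal S_u$ over a Zariski open subset of the base. The form $\omega$ has the same periods as $\Omega_u$. So the smallest rational subvariation of the second cohomology of the fibers containing $\omega$ is isomorphic to the smallest one of $\mathbb T_u$ containing $\Omega_u$. Both are direct summands.

The Leray isomorphism for the third cohomology of this family respects Hodge structures \cite{Zucker}, and takes $\eta$ to $(1+\xi)\,\Omega_u\,d\xi$. Since $h^{3,0}(X_u)=1$, the Hodge structure $T(X_u)$ is irreducible. It therefore maps isomorphically onto its image under pull-back and restriction.
\end{proof}

We next introduce coordinates. Write $\xi=e^{\tau/3}$, and integrate over the rays in the strip $|\im\tau|<\pi$, with coefficients $r_w$. As before, a ray stands for half of a loop around it. Since $\zeta\neq1$, such a loop can be closed near $0$ or $\infty$ to a twisted cycle. We obtain maps $I^\pm$ from $W'$ and from $W''$ to $\Q(\zeta)^\W$.

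\begin{lemma}\label{lem:Qform}
The map $I^+\colon W'\to\Q(\zeta)^\W$ is an isomorphism. It takes $U_u$ to the fixed space $U$ of the antilinear map
\[
 \mathfrak c(p)=\pm\,C(\tfrac13)^{-1}J\,\overline p,
\]
and takes the polarization to a multiple of $J$. In particular, $U$ is independent of $u$, and $G$ descends to a $\Q$-subgroup $G_U\subset\operatorname{GL}(U)$.
\end{lemma}
\begin{proof}
On the cut $t$-plane punctured at $0$, the twisted local system has monodromy $\zeta^{\pm1}$. A closed form representing a class in $W'$ therefore has a unique primitive there. The obstructions to continuing the primitive across the rays are the numbers $I^+_w$. So $I^+$ is injective, hence bijective.

Complex conjugation $W'\to W''$ conjugates the coordinates. The proof of~(\ref{connection}) uses only Stokes' theorem, so $I^-=C(\frac13)I^+$ on $W'$. Lemma~\ref{lem:inversion} gives $I^-\iota=\pm JI^+$. An element $p+\overline p$ of $W$ is fixed by $\iota$ exactly when $\iota\overline p=p$, which is the condition $\mathfrak c(p)=p$.

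The inner cycle of $w$ and the outer cycle of $w'\neq w$ have intersection number zero: they are either disjoint or carry orthogonal roots. For $w=w'$ the intersection is a local number at $a_w$, the same for all $w$. So the cup product of $W'$ with $W''$ is a multiple of $\sum_wI^+_wI^-_w$. On $U_u$ it is therefore a multiple of $J$.

Finally, $\mathfrak c$ normalizes $G$, by~(\ref{J}) and because $C(\frac13)\in G(\Q(\zeta))$.
\end{proof}

We set $p(u)=I^+\Omega_u(\frac13)$ and $\mathcal P(u)=[p(u)]$. By Proposition~\ref{prop:section}, this defines a holomorphic map $\mathcal P\colon\mathcal U\to\check{\mathcal D}$.

\begin{proposition}\label{prop:Gross}
The Hodge filtration of $U_u$ is the flag~(\ref{flag}) of $\mathcal P(u)$, and its Hodge group is contained in $G_U$. The real group $G_U(\R)$ is $E_{7(-25)}$, the point $\mathcal P(u)$ lies in its symmetric domain $\mathcal D$, and $U_u$ is the fiber of Gross's variation at $\mathcal P(u)$.
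\end{proposition}
\begin{proof}
By Theorem~\ref{thm:VHS}, the Hodge norm is comparable to a flat norm near every point of $\PP^1$. If $g(t)\,t^{1/3}\,\Omega_u\,dt/t$ is square-integrable, then $g$ is entire and bounded. Hence $F^3=\C p(u)$.

For $\varphi\in H_1$, the function $(\varphi,\Omega_u)$ is entire and vanishes at infinity. So $\varphi$ takes values in $F^1=\Omega_u^\perp$. The form $t^{1/3}\varphi\,dt/t$ is square-integrable, and Proposition~\ref{prop:section} gives $F^2\supset\g p(u)$. Both spaces have dimension 28. By Lemma~\ref{lem:Qform}, $F^1=p(u)^\perp$.

As $\mathfrak c$ normalizes $G$, the conjugate filtration is also of the form~(\ref{flag}). The stabilizers of the two flags contain a common maximal torus of $G$. The flags are opposite, so they are defined by opposite weights of this torus. Thus the Hodge grading is given by an element of $\g$ conjugate to a weight of $V$, and the Hodge group lies in $G_U$.

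This element has eigenvalues $0,\pm1$ on $\g$. Since $G_U$ preserves the polarization, the Weil operator induces a Cartan involution. These are the defining properties of a point of $\mathcal D$ and of the canonical variation.
\end{proof}

\section{The Hodge group}

We first specialize to the six-line locus $\h_0$, and then differentiate in the three normal directions. In this section we use the frame of $S^0$. By~(\ref{frames}), this replaces $p(u)$ by $Rp(u)$ and $C$ by $C^0$. For $u\in\h_0$, Lemma~\ref{lem:wedge} shows that $\mathcal P(u)$ is the point
\[
 \big[\,y_0(\tfrac13)\wedge y_1(\tfrac13)\wedge y_2(\tfrac13)\,\big]\ \in\ \operatorname{Gr}(3,6)\subset\check{\mathcal D}.
\]

\subsection{Specialization to six lines}

\begin{lemma}\label{lem:dense}
The set $\mathcal P(\h_0\cap\mathcal U)$ is Zariski dense in $\operatorname{Gr}(3,6)$.
\end{lemma}
\begin{proof}
Let $\mathbf T$ be the torus $b_1\cdots b_6=1$, and $\mathbf T^\circ$ the complement of the diagonals $b_i=b_j$. The points $u\in\h_0\cap\mathcal U$ give an open subset of the subtorus $Y=\{b_1b_2b_3=1\}$. The integrals~(\ref{yj}) continue analytically over $\mathbf T^\circ$ with linear monodromy, and the Zariski closure in question is invariant under the monodromy of $Y\cap\mathbf T^\circ$. It suffices to show that the Zariski closure of this monodromy group contains $\SL_6$.

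Choose a one-dimensional subtorus $Y_1\subset Y$ on which no $b_i/b_j$ is constant. The map $\mathbf T^\circ\to\mathbf T/Y_1$ is a fiber bundle away from the images of the pairwise intersections of the diagonals. These images do not cover $Y/Y_1$. Otherwise $Y$ would contain a component of such an intersection, and $w_0=\frac12(1,1,1,-1,-1,-1)$ would be a linear combination of two roots of $\SL_6$. So $Y$ contains a fiber of the bundle. The fundamental group of this fiber has normal image in $\pi_1(\mathbf T^\circ)$, and contains a meridian of every diagonal. Hence the image of $\pi_1(Y\cap\mathbf T^\circ)$ contains all meridians.

Now renumber the $b_i$ by increasing argument. Let $I_1,\dots,I_6$ be the coordinates on $\C^6$, and put $I_7=\zeta I_1$. The integral between two consecutive points is $\pm\nu_i$, where $\nu_i=I_i+I_{i+1}$. When these two points circle each other, the Picard-Lefschetz transformation fixes $\nu_i$ and changes only $I_i$ and $I_{i+1}$, by non-zero multiples of $\nu_i$. Its logarithm is thus a non-zero multiple of $N_i=d_i\otimes\nu_i$, where
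\[
 d_i=\mathbf e_i-\mathbf e_{i+1}\quad(i\le5),\qquad d_6=\mathbf e_6-\zeta^{-1}\mathbf e_1 .
\]
Since $\zeta\ne1$, the $d_i$ and the $\nu_i$ are bases. Also $\nu_i(d_{i\pm1})\neq0$, with indices modulo six. So the $N_i$ generate an irreducible Lie subalgebra of $\mathfrak{sl}_6$.

An irreducible subalgebra of $\mathfrak{sl}_6$ containing a nilpotent element of rank one is $\mathfrak{sl}_6$ or $\mathfrak{sp}_6$ \cite[Theorem~1.5]{KatzESDE}. In the second case, taking adjoints gives $\operatorname{tr}(N_1\cdots N_6)=\operatorname{tr}(N_6\cdots N_1)$. But these traces are $\zeta$ and $\zeta^{-1}$.
\end{proof}

For $a=1,2,3$, let $V_a\subset V$ be the span of the weight vectors with weights $\pm(\eps_i-\delta_a)$, $1\le i\le 6$. Put $p_0=p(u_0)$.

\begin{lemma}\label{lem:derivative}
For $h\in\h$, the derivative $\partial_hp(u_0)$ has a non-zero component in $V_a$ if and only if $\beta_a(h)\ne0$. The map $\mathcal P$ is an immersion at $u_0$.
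\end{lemma}
\begin{proof}
Let $\Omega=\Omega_{u_0}$, $\psi=\psi_0^0(\Omega)$, and let $\Omega'$ be the derivative $\partial_h\Omega_u$ at $u_0$. Differentiating the factors $(t-a_w)^{1/2}$ shows that $\Omega'\in H_1$ and $\psi_1(\Omega')=h\,\psi_0(\Omega)$. In the frame of $S^0$ this reads
\[
 \psi_1^0(\Omega')=RhR^{-1}\psi=h_0\,\psi-\frac12\sum_{a=1}^3\beta_a(h)\,(e_{\beta_a}+e_{-\beta_a})\,\psi ,
\]
where $h_0$ is the orthogonal projection of $h$ to $\h_0$. The first term lies in $\wedge^3\C^6$. The vector $(e_{\beta_a}+e_{-\beta_a})\psi$ lies in $V_a$, and it is non-zero because all twenty coordinates of $\psi$ are non-zero.

The map $\psi^0_1$ embeds $H_1/\langle\Omega,D\Omega\rangle$ in $V/\C\psi$. By Proposition~\ref{prop:section}, evaluation at $s=\frac13$ embeds the same space in $V/\C p_0$, and it sends $\Omega'$ to $\partial_hp(u_0)$. Both maps respect the decomposition~(\ref{branching}) into $\SL_6$-summands, since the local system at $u_0$ splits accordingly. This proves the first claim.

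If $d\mathcal P(h)=0$, then $h\in\h_0$ and $h\psi\in\C\psi$. So all weights of $\wedge^3\C^6$ take the same value on $h$. This gives $\eps_i(h)=0$ for all $i$, and hence $h=0$.
\end{proof}

\subsection{The general member}

\begin{proposition}\label{prop:E7}
For very general $u\in\mathcal U$, the Hodge group of $U_u$ is $G_U$.
\end{proposition}
\begin{proof}
Let $M\subset G_U$ be the Hodge group at a very general point, and $\m$ its complex Lie algebra. The group $M$ contains the Hodge group at every point of $\mathcal U$, and $\mathcal P(\mathcal U)$ lies in the orbit $M(\C)\cdot[p_0]$, which is closed in $\check{\mathcal D}$; see \cite{GGK}. By Lemma~\ref{lem:dense} this orbit contains $\operatorname{Gr}(3,6)$. Hence $\m p_0\supset\mathfrak{sl}_6\,p_0$.

The conjugation $\mathfrak c$ normalizes $\SL_6$, because $C^0(\frac13)\in\SL_6$. The vectors $p_0$ and $\mathfrak c(p_0)$ pair non-trivially, so they represent complementary three-planes in $\C^6$. The Hodge grading at $u_0$ is therefore given by the element of $\mathfrak{sl}_6$ with eigenvalues $\pm\frac12$ on these planes. The map $\g^{-1,1}\to V/\C p_0$ is injective, so $\m^{-1,1}\supset\mathfrak{sl}_6^{-1,1}$. The latter space and its conjugate generate $\mathfrak{sl}_6$. Thus $\m\supset\mathfrak{sl}_6$.

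By~(\ref{branching}), there are subspaces $P\subset\C^3$ and $P'\subset\C^{3*}$ with
\[
 \m=\mathfrak{sl}_6\oplus(\m\cap\mathfrak{sl}_3)\oplus(\wedge^2\C^6\otimes P)\oplus(\wedge^2\C^{6*}\otimes P').
\]
The Killing form of $\g$ is non-degenerate on the Hodge substructure $\m$. So the pairing of $P$ with $P'$ is perfect. Moreover,
\[
 \m p_0\ \subset\ \wedge^3\C^6\oplus(\C^6\otimes P')\oplus(\C^{6*}\otimes P).
\]
The left side contains all derivatives $\partial_hp(u_0)$. Apply Lemma~\ref{lem:derivative} with $h=\beta_a$. It shows that, for each $a$, the $a$-th standard basis vector lies in $P$ or its dual lies in $P'$. Therefore $\dim P=\dim P'\ge2$.

The bracket of $\wedge^2\C^6\otimes P$ with itself is $\wedge^4\C^6\otimes\wedge^2P$. If $\dim P=2$, then $P'$ contains the line $\wedge^2P$, which annihilates $P$. This contradicts the perfectness of the pairing. So $\dim P=\dim P'=3$, and $\m=\g$.
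\end{proof}

We arrive at our main result.

\begin{theorem}\label{thm:main}
There are polynomials $g_k$, depending holomorphically on a point $u$ of a seven-dimensional ball $\mathcal U$, such that the hypersurface~(\ref{main}) is birational to a Calabi-Yau threefold $X_u$, and the following holds.
\begin{enumerate}
\item There is a holomorphic immersion $\mathcal P\colon\mathcal U\to\mathcal D$ into the exceptional tube domain such that, for very general $u$, the Hodge structure $T(X_u)$ is the fiber of Gross's variation at $\mathcal P(u)$.
\item For very general $u$, the Hodge structure $T(X_u)$ has Hodge numbers $(1,27,27,1)$. Its Hodge group is a $\Q$-form of the simply connected group $E_7$, with real form $E_{7(-25)}$.
\item The general $X_u$ belong to an algebraic family of Calabi-Yau threefolds whose transcendental variation of Hodge structure has rank $56$ and connected algebraic monodromy group $E_7$. Its period image has dimension at least seven.
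\end{enumerate}
\end{theorem}
\begin{proof}
The threefolds were constructed in Proposition~\ref{prop:CY}. By Proposition~\ref{prop:E7}, $U_u$ is irreducible for very general $u$, so Lemma~\ref{lem:T} gives $T(X_u)\cong U_u$. Statements (1) and (2) now follow from Propositions~\ref{prop:Gross} and~\ref{prop:E7} and Lemma~\ref{lem:derivative}.

For (3), let $B$ be the Zariski closure of the set of tuples $(g_k)$ obtained from $u\in\mathcal U$. It is irreducible. Over a smooth dense open subset $B^\circ$, all fibers of the K3 fibration have only rational double points, so the proof of Proposition~\ref{prop:CY} applies. After shrinking $B^\circ$, the threefolds have a simultaneous projective resolution.

The points of $B^\circ$ that are not Hodge generic lie in countably many proper algebraic subvarieties \cite{CDK}. A very general $u$ therefore gives a Hodge-generic point. So the smallest rational subvariation containing $H^{3,0}$ has rank $56$ and generic Hodge group $G_U$. Only countably many points of $\mathcal D$ give isomorphic rational Hodge structures, so by (1) the period image has dimension at least seven. In particular, the monodromy is infinite by the theorem of the fixed part. The identity component of its Zariski closure is normal in $G_U$ \cite{Andre}, and hence equals $G_U$.
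\end{proof}

Paranjape \cite{Paranjape} showed that the six-line K3 surfaces are dominated by products of curves. Our threefolds also have their periods in a Hermitian symmetric domain, but they admit no such relation with abelian varieties.

\begin{corollary}
For very general $u$, the Hodge structure $T(X_u)$ does not belong to the Tannakian category generated by the Hodge structures of abelian varieties. In particular, $X_u$ is not dominated by a product of curves.
\end{corollary}
\begin{proof}
The Mumford-Tate group of an abelian variety has no simple factor of exceptional type \cite{Deligne}.
\end{proof}

\end{document}
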